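\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\lse}{\hat{\phi}_{ls}}
\newcommand{\ip}[2]{\langle #1,#2\rangle_n}
\def\qt#1{\qquad\text{#1}}
\def\argmin{\mathop{\rm argmin}}

\begin{document}

\title{The risk of convex least squares at every convex function in dimensions up to three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the least squares estimator (LSE) of a convex regression function of $d\le 3$ variables, computed over all convex functions, when the covariates are drawn from an arbitrary log-concave density. We determine its risk up to absolute constants at every convex function $\phi_0$, for every sample size $n$ and every noise level $\sigma$. The risk is of the order of $\sigma^2/n$ times the expected number of vertices of a random polyhedron inscribed in the epigraph of $\phi_0$. Equivalently, it is of the order of the mean square of an explicit local modulus of $\phi_0$. No estimator improves on this by more than a constant factor over a small neighborhood of any $\phi_0$. The upper bound needs only two moments of the errors, and it extends to misspecified models as an oracle inequality with leading constant one. On a polytope, the LSE attains the rate $n^{-4/(d+4)}$ with no logarithmic loss, and its risk at a piecewise affine function is of exact order $\nu(\log n)^d/n$, where $\nu$ counts the vertices of the pieces. A maximum of $k$ affine functions therefore costs a factor $k$ in the plane, but can cost $k^2$ in three dimensions.
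\end{abstract}

\section{Introduction}

Suppose that we observe $(X_1,Y_1),\dots,(X_n,Y_n)$ with
\begin{equation}\label{model}
Y_i=\phi_0(X_i)+\xi_i,\qt{$i=1,\dots,n$,}
\end{equation}
where $\phi_0$ is an unknown convex function on an open convex set $\Omega\subseteq\R^d$ and the $\xi_i$ are errors with mean zero. Models of this kind are used for production and cost functions, which usually depend on more than one input. Writing $\C$ for the class of all real-valued convex functions on $\Omega$, the LSE is
\[
\lse\in\argmin_{\psi\in\C}\sum_{i=1}^n\big(Y_i-\psi(X_i)\big)^2 .
\]
Its fitted values are the projection of the responses on a closed convex cone in $\R^n$. They are therefore unique, and they can be found by quadratic programming without any tuning. The estimator goes back to \citet{Hildreth54}, and its consistency for $d\ge2$ is due to \citet{SS11} and \citet{LG12}. We measure its accuracy by
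\[
\ell^2(\phi,\psi):=\frac1n\sum_{i=1}^n\big(\phi(X_i)-\psi(X_i)\big)^2 .
\]

For $d=1$, \citet{GS15} discovered that the risk of the LSE depends strongly on $\phi_0$. Up to logarithmic factors, it is at most $n^{-4/5}$ in general and at most $k^{5/4}/n$ if $\phi_0$ has $k$ affine pieces. They traced this to the uneven local size of $\C$, showed that $n^{-4/5}$ is locally unimprovable at functions with curvature, and named higher dimensions as a direction for their approach. \citet{Chat16} removed the logarithm from the first bound, and \citet{Bellec18} improved the second to $k\log(en/k)/n$.

The picture for $d\ge2$ is much less complete. Most results concern estimators that are given a bound on $\phi_0$ or on its slope \citep{BGS15,HW16,KDR19}. They show that the shape of $\Omega$ affects the rate. For the LSE itself, the strongest results that we know are those of \citet{KGGS24}, for a grid design in a polytope. When $d\le3$ they obtain the worst case rate $n^{-4/(d+4)}$ up to logarithmic factors. They also obtain the rate $k/n$ at functions with $k$ affine pieces, up to a power of $\log n$ that grows with the number of facets of the pieces. They prove that the LSE is suboptimal for $d\ge5$, and they leave open its rates under random design and on domains that are not polytopes. \citet{FGKS21} prove related adaptive upper bounds for log-concave density estimation with $d=2,3$. Finally, \citet{Chat14} describes the loss of any convex constrained LSE through a variational problem; see also \citet{Shang26}. That problem involves a localized Gaussian width, which must still be evaluated in each model.

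These works give upper bounds for particular families of functions, and lower bounds for particular examples. Three questions remain. What is the risk of the LSE at a \emph{given} convex function? Which geometric features of the function and of the design determine it? Could another estimator adapt better? We answer all three for $d\le3$, the main interest being in $d=2$ and $d=3$.

Throughout, $d\le3$ and $X_1,\dots,X_n$ are independent with a common law $P$. We assume that $P$ has a log-concave density $p$, positive on $\Omega$ and zero elsewhere. This includes the uniform distribution on any convex body and all nondegenerate Gaussian distributions. Except where stated otherwise, the errors are independent $N(0,\sigma^2)$ variables, independent of the covariates. No assumption other than convexity is made on $\phi_0$. Our contributions are as follows.

\begin{enumerate}
\item We find the order of the risk at every $\phi_0$ (Section~\ref{risk}). Let $U_1,\dots,U_n$ be independent uniform variables on $(0,1)$, independent of the covariates. Let $V_n(\phi_0)$ be the expected number of vertices of the lower convex hull of the points
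\begin{equation}\label{points}
\big(X_i,\ \phi_0(X_i)+\sigma\sqrt{U_i}\big)\in\R^{d+1},\qt{$i=1,\dots,n$.}
\end{equation}
There are absolute constants $c,C>0$ such that, for all $P$, $\phi_0$, $n$ and $\sigma$,
\begin{equation}\label{headline}
c\,\frac{\sigma^2V_n(\phi_0)}{n}\ \le\ \E_{\phi_0}\ell^2(\lse,\phi_0)\ \le\ C\,\frac{\sigma^2V_n(\phi_0)}{n}.
\end{equation}
We also give an equivalent deterministic formula. It yields exact rates, including the powers of $\log n$, for polytopes, balls and Gaussian designs.

\item We describe the cone $\C$ near an arbitrary $\phi_0$ (Section~\ref{local}). The domain splits into cells adapted to $\phi_0$ and $P$. At the resolution of the data, each cell that is expected to contain an observation carries a bounded number of degrees of freedom. We prove this from above and from below.

\item We show that the LSE is locally minimax, up to an absolute constant, at every convex function (Section~\ref{opt}).

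\item We extend the upper bound to nonconvex regression functions, to heteroscedastic errors with two moments, and to a truncated out-of-sample loss (Section~\ref{mis}).
\end{enumerate}

Several ideas come from earlier work. Our cells are functional versions of the regions of \citet{Macbeath52}, whose covering properties and link with random polytopes were developed by \citet{ELR70} and \citet{BL88}. Our modulus plays the role that the local modulus of \citet{CLX13} plays in univariate pointwise inference. The use of interior boundedness of convex functions on dyadic pieces appears in \citet{GS15} and \citet{GW17}. The main new step is to let the pieces, and the resolution on each piece, depend on $\phi_0$. We then bound a \emph{penalized} supremum separately on each piece. These bounds add up with no logarithmic loss.

\section{Risk Analysis of the LSE}\label{risk}

We begin with notation. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$, and $|A|$ for the volume of a set $A$. Let $\ip{f}{g}:=n^{-1}\sum_if(X_i)g(X_i)$, with norm $\|\cdot\|_n$. We use the same notation for vectors such as $\xi=(\xi_1,\dots,\xi_n)$. The norm of $L^2(P)$ is $\|\cdot\|_P$.

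For $x\pm y\in\Omega$, put $\Delta(x,y):=\phi_0(x+y)+\phi_0(x-y)-2\phi_0(x)$. For $x\in\Omega$ and $t>0$, define
\begin{align*}
M(x,t)&:=\big\{y\in\R^d:\ p(x\pm y)\ge p(x)/2\ \text{ and }\ \Delta(x,y)\le t\big\},\\
m(x,t)&:=n\,p(x)\,|M(x,t)| .
\end{align*}
On the set $x+M(x,t)$, the density is nearly constant and $\phi_0$ is within $t$ of an affine function. The expected number of observations in this set is of order $m(x,t)$. Balancing the bias $t$ against the standard error $\sigma/\sqrt{m(x,t)}$ gives the \emph{local modulus} and its mean square:
\begin{equation}\label{omega}
\omega(x):=\sup\big\{t\in(0,\sigma]:\ t^2m(x,t)\le\sigma^2\big\},\qquad
R_n(\phi_0):=\int\omega^2\,dP .
\end{equation}
These quantities are unchanged by an affine change of the covariates, and by the addition of an affine function to $\phi_0$. The same is true of the risk. Here is our main result.

\begin{thm}\label{main}
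For every log-concave $P$ in dimension $d\le3$, every $\phi_0\in\C$, every $n\ge1$ and every $\sigma>0$,
\[
c\,R_n(\phi_0)\ \le\ \E_{\phi_0}\ell^2(\lse,\phi_0)\ \le\ C\,R_n(\phi_0).
\]
\end{thm}

The next theorem turns this into~\eqref{headline}. One of the points~\eqref{points} is called a vertex of the lower convex hull if the graph of some affine function passes through it and strictly below all the others.

\begin{thm}\label{vert}
In the setting of Theorem~\ref{main}, $R_n(\phi_0)\asymp\sigma^2V_n(\phi_0)/n$.
\end{thm}

We give two applications. The first isolates the effect of the design. When $\phi_0$ is affine, $n/\sigma^2$ times the risk is the expected statistical dimension of the cone of convex fits.

\begin{cor}\label{aff}
Let $u_k$ be the expected number of vertices of the convex hull of $X_1,\dots,X_k$. If $\phi_0$ is affine, then
\[
\E_{\phi_0}\ell^2(\lse,\phi_0)\asymp\frac{\sigma^2}{n}\sum_{k=1}^n\frac{u_k}{k}.
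\]
For $n\ge2$, this is of order $\sigma^2(\log n)^{(d+1)/2}/n$ if $P$ is Gaussian. It is of order $\sigma^2n^{-2/(d+1)}$ if $P$ is uniform on a ball and $d\ge2$.
\end{cor}

The second application is the multivariate counterpart of the two risk bounds of \citet{GS15}. The \emph{pieces} of a maximum of finitely many affine functions are the maximal full-dimensional polytopes in $\overline\Omega$ on which it is affine.

\begin{cor}\label{poly}
Let $P$ be uniform on a polytope.
\begin{enumerate}
\item[(i)] Suppose that the polytope is a union of $N$ simplices with disjoint interiors, and that $\phi_0$ is uniformly within $B\ge0$ of an affine function on the interior of each. Then
\[
\E_{\phi_0}\ell^2(\lse,\phi_0)\le C\Big(\frac{NB^{d/2}\sigma^2}{n}\Big)^{4/(d+4)}+C\,\frac{\sigma^2N}{n}\log^d\Big(e+\frac nN\Big).
\]
\item[(ii)] Suppose that $\phi_0$ is a maximum of finitely many affine functions, and let $\nu$ be the sum over its pieces of their numbers of vertices. Then
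\[
c\,\frac{\sigma^2\nu}{n}\log^dn\ \le\ \E_{\phi_0}\ell^2(\lse,\phi_0)\ \le\ C\,\frac{\sigma^2\nu}{n}\log^d\Big(e+\frac n\nu\Big).
\]
The upper bound holds for all $n$, and the lower bound for $n\ge n_0(\phi_0,\Omega,\sigma)$.
\end{enumerate}
\end{cor}

\begin{remark}[The LSE pays for vertices]
Let $\phi_0$ have $k$ pieces. On a square, Euler's formula gives $\nu\asymp k$, so the risk is of order $\sigma^2k(\log n)^2/n$ for large $n$. Three dimensions are different. Let $g:[-1,1]\to[0,1]$ be convex with $k/2$ affine pieces, and on $(-1,1)^3$ put
\[
\phi_0(x):=\max\{g(x_1)+x_3,\ g(x_2)-x_3\}.
\]
Each piece of the first kind shares a facet with each piece of the second kind, so $\nu\asymp k^2$. The risk is thus of order $\sigma^2k^2(\log n)^3/n$, although $\phi_0$ is described by $4k$ parameters.
\end{remark}

\begin{remark}[Adaptation to the number of active variables]
Let $P$ be uniform on $(0,1)^d$ and let $\phi_0(x)=x_1^2+\dots+x_r^2$ with $1\le r\le d$. Writing $s_i=\min(x_i,1-x_i)$, we have
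\[
m(x,t)\asymp n\prod_{i\le r}\min(\sqrt t,s_i)\prod_{i>r}s_i .
\]
Solving~\eqref{omega} and integrating shows that, for fixed $\sigma$, the risk is of exact order $n^{-4/(r+4)}$. The LSE thus achieves the $r$-dimensional rate without being told which variables matter. The case $r=d$ shows that the power of $n$ in Corollary~\ref{poly}(i) is sharp.
\end{remark}

\begin{remark}[Higher dimensions]
Theorem~\ref{main} is false for $d\ge5$, for the reason found by \citet{KGGS24}. Take $\phi_0=0$ and $P$ uniform on the cube, so that $R_n(\phi_0)=O(\sigma^2(\log n)^d/n)$. Divide the cube into about $n$ subcubes of side $r$. In each subcube that contains exactly one $X_i$, add to $|x|^2$ a smooth bump whose height is a small multiple of $r^2$ and whose sign is that of $\xi_i$. The result $g$ is convex and bounded, and $\E\ip{\xi}{g}$ is of order $\sigma r^2$. Since $\C$ is a cone, $\ip{\xi}{g}\le\|\lse\|_n\|g\|_n$. The risk is therefore at least of order $\sigma^2n^{-4/d}$. We do not treat $d=4$.
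\end{remark}

The proofs are in Section~\ref{proofs}. They rest on two facts about the part of $\C$ that lies near $\phi_0$, which we establish next.

\section{The Local Structure of the Cone of Convex Functions}\label{local}

Fix $\phi_0\in\C$ and write $R_n=R_n(\phi_0)$. The set $\V:=\{f-\phi_0:f\in\C\}$ is convex and contains $0$. For $\lambda>0$, let
\[
G(\lambda):=\sup_{v\in\V}\big\{\ip{\xi}{v}-\lambda\|v\|_n^2\big\}.
\]
The first theorem bounds the size of $\V$ from above. Its first part needs only the following condition on the errors.
\begin{itemize}
\item[(E)] Given $X_1,\dots,X_n$, the errors are independent, with mean zero and variance at most $\sigma^2$.
\end{itemize}

\begin{thm}\label{upper}
Under {\rm (E)}, $\E G(\lambda)\le CR_n/\lambda$ for $0<\lambda\le1$. If the errors are $N(0,\sigma^2)$, then also $\E G(\lambda)\le C\lambda^{-1/7}R_n$ for $\lambda\ge1$.
\end{thm}

The second theorem bounds the size of $\V$ from below.

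\begin{thm}\label{prior}
For $N(0,\sigma^2)$ errors, there is a finitely supported prior $\pi$ on $\{\phi\in\C:\|\phi-\phi_0\|_P^2\le R_n\}$ such that every estimator $\tilde\phi$ satisfies
\[
\int\E_\phi\ell^2(\tilde\phi,\phi)\,d\pi(\phi)\ge cR_n .
\]
\end{thm}

\subsection{A decomposition of the domain into cells}

Write $M_x:=M(x,\omega(x))$.

\begin{lemma}\label{geom}
Let $x\in\Omega$ and $t>0$.
\begin{enumerate}
\item[(i)] $M(x,t)$ is a bounded, symmetric, convex neighborhood of $0$. If $\alpha$ is a supporting affine function of $\phi_0$ at $x$, then on $x+M(x,t)$ we have
\[
p(x)/2\le p\le2p(x)\qt{and}\qquad 0\le\phi_0-\alpha\le t.
\]
\item[(ii)] For $s\ge1$, $M(x,t)\subseteq M(x,st)\subseteq sM(x,t)$.
\item[(iii)] If $z\in x+M_x/8$, then $\omega(x)/12\le\omega(z)\le12\,\omega(x)$ and $M_x/48\subseteq M_z\subseteq48M_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Delta(x,\cdot)$ is convex and even, and it vanishes at $0$. The superlevel sets of $p$ at positive levels are convex and bounded. This gives the first claim in (i). The bounds on $p$ follow from $p(x+y)p(x-y)\le p(x)^2$. The bounds on $\phi_0-\alpha$ hold because $\Delta(x,y)$ is the sum of the two nonnegative numbers $(\phi_0-\alpha)(x\pm y)$. Part (ii) follows from $\Delta(x,y/s)\le\Delta(x,y)/s$ and the log-concavity of $p$.

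For (iii), write $M=M(x,t)$, and first let $z\in x+M/2$ and $y\in M/2$. Then $z\pm y\in x+M$, so (i) gives $\Delta(z,y)\le2t$ and $p(z\pm y)\ge p(z)/4$. Halving $y$ and using convexity and log-concavity, we get $y/2\in M(z,t)$. Hence $M/4\subseteq M(z,t)$. If $z\in x+M/8$, it follows that $x\in z+M(z,t)/2$, and we may exchange $x$ and $z$. Thus
\begin{equation}\label{four}
M(x,t)/4\subseteq M(z,t)\subseteq4M(x,t)\qt{for $z\in x+M(x,t)/8$.}
\end{equation}
Put $g_x(t):=t^2m(x,t)$. By (ii),
\begin{equation}\label{growth}
s^2g_x(t)\le g_x(st)\le s^{d+2}g_x(t)\qt{for $s\ge1$.}
\end{equation}
So $g_x$ is continuous and strictly increasing. In particular $g_x(\omega(x))\le\sigma^2$, with equality if $\omega(x)<\sigma$.

Now take $t=\omega(x)$ in~\eqref{four}. The numbers $g_z(t)$ and $g_x(t)$ differ by a factor of at most $2\cdot4^d\le128$. By~\eqref{growth}, $g_z(t/12)\le\sigma^2$, and if $t<\sigma$ then $g_z(12t)>\sigma^2$. This proves the bounds on $\omega(z)$. The inclusions follow from (ii) and~\eqref{four}.
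\end{proof}

Part (iii) says that the sets $M_x$ are the unit balls of a slowly varying metric in the sense of \citet[Section~1.4]{Hormander}. The next lemma is the usual covering argument for such metrics.

\begin{lemma}\label{cells}
There are absolute constants $b\in(0,1/300)$ and $C_0\ge1$, and countably many points $x_j\in\Omega$, with the following properties. Write $M_j:=M_{x_j}$, $t_j:=\omega(x_j)$ and $m_j:=m(x_j,t_j)$.
\begin{enumerate}
\item[(i)] The cores $B_j:=x_j+bM_j$ are disjoint.
\item[(ii)] $\Omega$ has a measurable partition into sets $S_j\subseteq x_j+M_j/300$.
\item[(iii)] No point lies in more than $C_0$ of the sets $T_j:=x_j+M_j/8$.
\item[(iv)] The numbers $e_j:=t_j^2m_j$ satisfy $e_j=\sigma^2\min(1,m_j)$ and $\sum_je_j\asymp nR_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b:=1/(600\cdot48^2)$, and choose a maximal family of points whose cores are disjoint. It is countable because the cores have interior points. For any $x\in\Omega$, the set $x+bM_x$ meets some $B_j$, at a point $z$ say. Lemma~\ref{geom}(iii) gives $M_x\subseteq48M_z\subseteq48^2M_j$. Hence
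\[
x\in x_j+b(1+48^2)M_j\subseteq x_j+M_j/300,
\]
which proves (ii).

If $z\in T_j$, then $B_j\subseteq z+12M_z$ and $|B_j|\ge(b/48)^d|M_z|$. The cores are disjoint, so comparing volumes proves (iii).

If $t_j<\sigma$, then $e_j=\sigma^2$ and $m_j>1$. If $t_j=\sigma$, then $m_j\le1$. This gives the formula for $e_j$. By Lemma~\ref{geom}, the integrals of $\omega^2$ with respect to $P$ over $B_j$ and over $T_j$ are both of order $e_j/n$. The cores are disjoint and the sets $T_j$ cover $\Omega$, so $\sum_je_j\asymp nR_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}

For a set $A$, write $\|v\|_A^2:=\sum_{i:X_i\in A}v(X_i)^2$, and define
\[
Z_j(\lambda):=\sup_{v\in\V}\Big\{\sum_{i:X_i\in S_j}\xi_iv(X_i)-\lambda\|v\|_{T_j}^2\Big\}\ \ge 0 .
\]
Parts (ii) and (iii) of Lemma~\ref{cells} give $nG(\lambda)\le\sum_jZ_j(\lambda/C_0)$. By part (iv), it is enough to prove that
\begin{equation}\label{onecell}
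\E Z_j(\lambda)\le
\begin{cases}
Ce_j/\lambda&\text{for $\lambda\le1$, under (E),}\\
Ce_j\lambda^{-(4-d)/(4+d)}&\text{for $\lambda\ge1$ and Gaussian errors,}
\end{cases}
\end{equation}
because $1/7\le(4-d)/(4+d)\le1$. We fix $j$ and drop it from the notation.

\subsubsection{Cells with few observations}

Maximizing over each value $v(X_i)$ separately gives
\begin{equation}\label{trivial}
Z(\lambda)\le\frac1{4\lambda}\sum_{i:X_i\in S}\xi_i^2 .
\end{equation}
Since $nP(S)\le Cm$, this proves~\eqref{onecell} when $m\le1$. From now on $m>1$, so that $t=\sigma/\sqrt m$ and $e=\sigma^2$.

By John's theorem, we may choose affine coordinates in which $T$ is centered at $0$, contains the open unit ball, and lies in the ball of radius $\sqrt d$. Then $T$ contains the $2^d+1$ cubes of Lemma~\ref{few}. Also $S$ lies in the ball of radius $8\sqrt d/300$, and hence in the cube $Q_0/2$ of that lemma.

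The number of observations in $T$, or in any one of these cubes, is binomial with mean of order $m$. Let $\G$ be the event that each cube contains at least $cm$ observations and $T$ contains at most $Cm$. With suitable constants, Chernoff's bound gives
\begin{equation}\label{bad}
\P(\G^c)\le C\exp(-cm).
\end{equation}
We apply~\eqref{trivial}, take the expectation given the covariates, and use the Cauchy--Schwarz inequality. This yields
\[
\E[Z(\lambda)1_{\G^c}]\le C\sigma^2\lambda^{-1}m\exp(-cm/2)\le C\sigma^2/\lambda .
\]
It remains to bound the conditional expectation of $Z(\lambda)$, given covariates in $\G$.

\subsubsection{Chaining within a cell}

Let $\alpha$ support $\phi_0$ at the center of $T$, and let $v=f-\phi_0\in\V$. On $\G$, each of the cubes contains an observation at which $|v|\le C\|v\|_T/\sqrt m$. Since $|\phi_0-\alpha|\le\sigma/\sqrt m$ on $T$, Lemma~\ref{few} applies to the convex function $f-\alpha$ with
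\[
D=C(\|v\|_T+\sigma)/\sqrt m .
\]
It shows that $f-\alpha$ is bounded by $CD$ and is $CD$-Lipschitz on $Q_0/2$. In particular,
\begin{equation}\label{supbd}
\sup_S|v|\le C(\|v\|_T+\sigma)/\sqrt m\qt{on $\G$, for all $v\in\V$.}
\end{equation}

For $0<r\le\sigma$, put
\[
\V_r:=\{v\in\V:\|v\|_T\le r\},\qquad \Xi_r:=\sup_{v\in\V_r}\sum_{i:X_i\in S}\xi_iv(X_i).
\]
The theorem of \citet{Bronshtein76} states that the convex functions on a fixed cube that are bounded by $1$ and $1$-Lipschitz have metric entropy at most $Cu^{-d/2}$ at radius $u$, in the supremum norm. Therefore, in the supremum norm on $S$, the class $\V_r$ has radius at most $C\sigma/\sqrt m$ and metric entropy at most
\begin{equation}\label{entropy}
C\Big(\frac{\sigma}{u\sqrt m}\Big)^{d/2}\qt{at radius $u$.}
\end{equation}
Since $\V$ is convex and contains $0$, every $v\in\V$ satisfies $\sum_{X_i\in S}\xi_iv(X_i)\le\Xi_r(1+\|v\|_T/r)$. Consequently,
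\begin{equation}\label{peel}
Z(\lambda)\le\Xi_r+\frac{\Xi_r^2}{4\lambda r^2}.
\end{equation}
We bound the second moment of $\Xi_r$ with Dudley's entropy integral, in its sub-Gaussian form \citep[Section~2.2]{VW96}. All expectations in the rest of the proof are conditional on the covariates.

First assume (E) and take $r=\sigma$. By symmetrization we may multiply the $\xi_i$ by independent random signs, at the cost of a factor $4$ in the second moment of the supremum of the absolute value. Given the $\xi_i$, the resulting process is sub-Gaussian for the supremum norm on $S$ multiplied by $(\sum_{X_i\in S}\xi_i^2)^{1/2}$. Because $d<4$, the entropy integral of~\eqref{entropy} converges and is at most $C\sigma/\sqrt m$. Hence
\[
\E\,\Xi_\sigma^2\le C\,\frac{\sigma^2}{m}\,\E\sum_{i:X_i\in S}\xi_i^2\le C\sigma^4 .
\]
Together with~\eqref{peel}, this proves the first line of~\eqref{onecell}.

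For Gaussian errors we chain in the norm $\|\cdot\|_S$ instead. On $\G$, this norm is at most $C\sqrt m$ times the supremum norm on $S$. So in this norm $\V_r$ has radius at most $r$ and entropy at most $C(\sigma/u)^{d/2}$. It follows that
\[
(\E\,\Xi_r^2)^{1/2}\le C\sigma\int_0^r(\sigma/u)^{d/4}\,du\le C\sigma^2(r/\sigma)^{1-d/4}.
\]
Taking $r=\sigma\lambda^{-4/(d+4)}$ in~\eqref{peel} proves the second line of~\eqref{onecell}. \qed

\subsection{Proof of Theorem~\ref{prior}}

We perturb $\phi_0$ by taking its maximum with affine functions, as \citet{GS15} do with chords. In several dimensions, the slope must be chosen so that the perturbation is small. The next lemma does this by centering the perturbation at $x$, in the spirit of the minimal caps of convex geometry \citep{BL88}.

\begin{lemma}\label{cap}
For every $x\in\Omega$ and $t>0$, there is an affine function $a$ with $a(x)=\phi_0(x)+t$ such that $w:=(a-\phi_0)_+$ satisfies
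\[
n\|w\|_P^2\le Ct^2m(x,t).
\]
\end{lemma}

\begin{proof}
Translate so that $x=0$, and consider
\[
J(\theta):=\int\big(\phi_0(0)+t+\theta\cdot y-\phi_0(y)\big)_+^2\,dP(y),\qt{$\theta\in\R^d$.}
\]
The function $\phi_0$ has an affine minorant and $P$ has finite second moments, so $J$ is finite and differentiable. Near $0$, $\phi_0$ is bounded and $p$ is bounded below, so $J(\theta)\to\infty$ as $|\theta|\to\infty$. Let $a$ correspond to a minimizer of $J$. The first order condition reads $\int y\,w(y)p(y)\,dy=0$. Thus $q:=wp$ is an integrable log-concave function with barycenter $0$.

The claim is invariant under linear changes of variables, so we may assume that the density $q/\int q$ has identity covariance. By \citet[Theorem~5.14]{LV07}, a log-concave density with mean zero and identity covariance lies between two positive constants, depending only on $d$, on the ball $\{|y|\le1/10\}$. It follows that
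\[
\int q\le Cq(0)=Ctp(0)\qt{and}\qquad q(y)\ge c\,tp(0)\quad\text{for $|y|\le1/10$.}
\]
For such $y$ we have $w(\pm y)>0$, and therefore $w(y)+w(-y)=2t-\Delta(0,y)$. This gives $\Delta(0,y)\le2t$ and $w(\pm y)\le2t$, and hence $p(\pm y)\ge cp(0)$. By convexity and log-concavity, $M(0,t)$ contains a ball whose radius is an absolute constant. So $|M(0,t)|\ge c$.

Finally, $a-\phi_0$ is concave, equals $t$ at $0$, and is positive at $-y/(10|y|)$ for every $y\ne0$. Therefore $w(y)\le t(1+10|y|)$ on $\Omega$, and
\[
\|w\|_P^2=\int wq\le t(1+10\sqrt d)\int q\le Ct^2p(0)\le Ct^2p(0)|M(0,t)| .\qedhere
\]
\end{proof}

We now construct the prior. Choose a finite set $I$ of cells such that $e_I:=\sum_{j\in I}e_j$ is at least half of $\sum_je_j$. Then $e_I\asymp nR_n$. For $j\in I$, let $a_j$ and $w_j$ be given by Lemma~\ref{cap} with $x=x_j$ and $t=t_j$, so that
\begin{equation}\label{wj}
n\|w_j\|_P^2\le Ce_j\le C\sigma^2 .
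\end{equation}
For $y\in M_j$, the two numbers $(a_j-\phi_0)(x_j\pm y)$ have sum at least $t_j$. Hence $w_j\ge t_j/2$ on at least half of the volume of the core $B_j$. This part of $B_j$ has probability at least $cm_j/n$. By~\eqref{wj} and Markov's inequality, $P(w_j>Lt_j)\le Cm_j/(nL^2)$ for every $L>0$. So for a large absolute constant $L$, the disjoint sets
\[
H_j:=\{x\in B_j:\ t_j/2\le w_j(x)\le Lt_j\}
\]
satisfy $P(H_j)\ge cm_j/n$.

For $\tau\in\{0,1\}^I$, put
\[
w_\tau:=\max_{j\in I}\tau_jw_j,\qquad \phi_\tau:=\phi_0+sw_\tau ,
\]
where $s\in(0,1]$. The function $\phi_0+w_\tau$ is the maximum of $\phi_0$ and some affine functions. Therefore $\phi_\tau$ is convex. Also
\[
\|\phi_\tau-\phi_0\|_P^2\le s^2\sum_{j\in I}\|w_j\|_P^2\le R_n
\]
if $s$ is a small absolute constant, which we now fix. Let $\pi$ be the law of $\phi_\tau$ when the $\tau_j$ are independent Bernoulli variables with mean $\rho\le1/2$. The supports of the $w_j$ can overlap heavily, and we will take $\rho$ small to make this harmless.

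Fix $i\le n$, $j\in I$ and $x\in H_j$. Condition on $X_i=x$ and on all coordinates of $\tau$ except $\tau_j$. Let $w'$ be the value of $w_\tau$ when $\tau_j=0$. Two hypotheses remain, with prior probabilities $1-\rho$ and $\rho$. Their regression functions differ by $\delta:=s(w_j-w')_+\le w_j$. By~\eqref{wj}, the Kullback--Leibler divergence between the two laws of the data is
\[
\frac{(n-1)\|\delta\|_P^2+\delta(x)^2}{2\sigma^2}\le\frac{C\sigma^2+L^2t_j^2}{2\sigma^2}\le C .
\]
Two densities with divergence $\kappa$ have a minimum whose integral is at least $\exp(-\kappa)/2$ \citep[Lemma~2.6]{Tsybakov}. The conditional Bayes risk for estimating $\phi_\tau(x)$ is therefore at least
\[
c\rho\,\delta(x)^2\ \ge\ c\rho s^2\big(t_j^2/8-w'(x)^2\big).
\]
The prior mean of $w'(x)^2$ is at most $\rho\sum_{k\in I}w_k(x)^2$. We integrate over $x\in H_j$, sum over $j$, and average over $i$. Since the $H_j$ are disjoint, every estimator has Bayes risk at least
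\[
c\rho s^2\Big(\frac18\sum_{j\in I}t_j^2P(H_j)-\rho\sum_{k\in I}\|w_k\|_P^2\Big)\ \ge\ c\rho s^2(c_1-C_1\rho)\frac{e_I}{n},
\]
where $c_1$ and $C_1$ are absolute constants. Taking $\rho=\min\{1/2,c_1/(2C_1)\}$ completes the proof. \qed

\section{Proofs of the Risk Bounds}\label{proofs}

\subsection{Proof of Theorem~\ref{main}}

Let $\hat v:=\lse-\phi_0$. It maximizes $2\ip{\xi}{v}-\|v\|_n^2$ over $\V$, and the maximum is $2G(1/2)$. Since $\V$ is convex and contains $0$, we also have $\|\hat v\|_n^2\le\ip{\xi}{\hat v}$. Hence
\begin{equation}\label{basic}
\|\hat v\|_n^2\le2\ip{\xi}{\hat v}-\|\hat v\|_n^2=2G(1/2).
\end{equation}
The upper bound now follows from Theorem~\ref{upper}.

For the lower bound, we first show that $\E G(1/2)\ge cR_n$. Draw $\phi$ from the prior of Theorem~\ref{prior}, independently of the covariates and the errors. Form the auxiliary responses $Y_i'=\phi(X_i)+\xi_i$. Let $\bar v$ be the posterior mean of $\phi-\phi_0$ given the covariates and $Y'$. Then $\bar v\in\V$, and $\E\|\bar v\|_n^2\le R_n$ by Jensen's inequality.

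Differentiating Bayes' formula shows that $\sigma^2\,\partial\bar v(X_i)/\partial Y_i'$ is the posterior variance of $\phi(X_i)$. By Gaussian integration by parts, $\E\ip{\xi}{\bar v}$ therefore equals the Bayes risk. By Theorem~\ref{prior}, this is at least $c_2R_n$ for an absolute constant $c_2\in(0,1]$. Since $c_2\bar v\in\V$, we obtain
\[
2\,\E G(1/2)\ge2c_2\E\ip{\xi}{\bar v}-c_2^2\E\|\bar v\|_n^2\ge c_2^2R_n .
\]
On the other hand, for every $\lambda\ge1$,
\[
G(1/2)\le\ip{\xi}{\hat v}\le G(\lambda)+\lambda\|\hat v\|_n^2 .
\]
The second part of Theorem~\ref{upper} now gives
\[
\tfrac12c_2^2R_n\le C\lambda^{-1/7}R_n+\lambda\,\E\|\hat v\|_n^2 .
\]
Taking $\lambda$ to be a large absolute constant proves the lower bound. \qed

\subsection{Proof of Theorem~\ref{vert}}

By Lemma~\ref{geom}(i), $m(x,t)\le2n$, so that $\omega^2\ge\sigma^2/(2n)$. This settles the case $n=1$, in which $V_1=1$. Let $n\ge2$.

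Let $h(x,t)$ be the conditional probability that the first of the points~\eqref{points} is a vertex, given $X_1=x$ and $\sigma\sqrt{U_1}=t$. Then
\begin{equation}\label{Vint}
\frac{\sigma^2V_n(\phi_0)}{n}=\int\!\!\int_0^\sigma2t\,h(x,t)\,dt\,dP(x).
\end{equation}
We show that the inner integral is of order $\omega(x)^2$. As before, write $g_x(t)=t^2m(x,t)$.

Let $a$ and $w$ be given by Lemma~\ref{cap}. Any other point lies on or below the graph of $a$ with probability $\int\min(1,w^2/\sigma^2)\,dP\le Cg_x(t)/(n\sigma^2)$. Hence $h(x,t)\ge1-Cg_x(t)/\sigma^2$. By~\eqref{growth}, this is at least $1/2$ for $t\le c\,\omega(x)$. This proves the lower bound.

For the upper bound, let $\omega(x)<t\le\sigma$. Then $g_x(t)\ge\sigma^2t^2/\omega(x)^2$ by~\eqref{growth}. Subtract from $\phi_0$ a supporting affine function at $x$, so that $\phi_0(x)=0$ and $\phi_0\le t/4$ on $x+M(x,t/4)$. In coordinates where $M(x,t/4)$ is in John's position, each of the $2^d$ orthants based at $x$ contains a fraction at least $c$ of the volume of $x+M(x,t/4)$.

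Suppose that each of these $2^d$ parts contains some $X_k$ with $k\ge2$ and $\sigma\sqrt{U_k}\le t/2$. The corresponding points~\eqref{points} have height at most $3t/4$, and $x$ lies in the convex hull of these $X_k$ by Lemma~\ref{few}. The first point has height $t$, so it is not a vertex. For a given part and a given $k$, the event in question has probability at least
\[
c\,\frac{m(x,t/4)}{n}\cdot\frac{t^2}{4\sigma^2}\ge\frac{c\,g_x(t)}{n\sigma^2},
\]
by Lemma~\ref{geom}(ii). Therefore $h(x,t)\le2^d\exp(-ct^2/\omega(x)^2)$. Using this for $t>\omega(x)$ and $h\le1$ otherwise, we bound the inner integral in~\eqref{Vint} by $C\omega(x)^2$. \qed

\subsection{Proof of Corollary~\ref{aff}}

We may take $\phi_0=0$. The set $M(x,t)=:M(x)$ then does not depend on $t$. With $\mu(x):=p(x)|M(x)|\le2$, we have
\begin{equation}\label{mu}
\frac{nR_n}{\sigma^2}=\int\min\{n,1/\mu(x)\}\,dP(x).
\end{equation}
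Let $h_k(x)$ be the probability that $x$ is a vertex of the convex hull of $x,X_2,\dots,X_k$, so that $u_k/k=\int h_k\,dP$. For the function $a$ of Lemma~\ref{cap}, Markov's inequality gives $P(a\ge a(x))\le C\mu(x)$. Combined with the orthant argument of the last proof, this gives
\[
1-C(k-1)\mu(x)\le h_k(x)\le2^d\exp\{-c(k-1)\mu(x)\}.
\]
Hence $\sum_{k\le n}h_k(x)\asymp\min\{n,1/\mu(x)\}$. The first claim follows from~\eqref{mu} and Theorem~\ref{main}.

For the standard Gaussian law, $M(x)=\{y:|y|^2+2|x\cdot y|\le2\log2\}$, whose volume is of order $1/(1+|x|)$. So~\eqref{mu} is of the order of $\int\min\{np(x),1+|x|\}\,dx\asymp(\log n)^{(d+1)/2}$. For the unit ball, $\mu(x)\asymp(1-|x|)^{(d+1)/2}$, and~\eqref{mu} is of order $n^{(d-1)/(d+1)}$ when $d\ge2$. \qed

\subsection{Proof of Corollary~\ref{poly}}

By Theorem~\ref{main}, it is enough to estimate $R_n$.

\subsubsection{The upper bounds}

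Let $\Sigma$ be one of the simplices, with barycentric coordinates $s_0,\dots,s_d$. By symmetry, it suffices to consider the part $\Sigma_0$ where $s_0$ is the largest coordinate. On $\Sigma_0$ we have $s_0\ge1/4$ and $s_1,\dots,s_d\le1/2$.

In the coordinates $s_1,\dots,s_d$, divide each dyadic box $\prod_i[2^{-k_i-1},2^{-k_i}]$, $k_i\ge1$, into $8^d$ congruent boxes. Keep those that meet $\Sigma_0$. They cover $\Sigma_0$ up to a null set. For each such box $Q$, the concentric box $3Q$ lies in the interior of $\Sigma$, and $P(Q)\asymp P(\Sigma)2^{-(k_1+\dots+k_d)}$. Summing the bound of Lemma~\ref{box} over these boxes gives
\[
\int_\Sigma\omega^2\,dP\le CP(\Sigma)^{d/(d+4)}\Big(\frac{B^{d/2}\sigma^2}{n}\Big)^{4/(d+4)}+C\,\frac{\sigma^2}{n}\log^d\big(e^d+nP(\Sigma)\big).
\]
Both terms are concave in $P(\Sigma)$. Summing over the $N$ simplices and applying Jensen's inequality proves (i).

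In dimension $d\le3$, a polytope with $l$ vertices can be divided into at most $2l$ simplices, by triangulating its boundary and coning from a vertex. After further subdivision if necessary, (i) applies to a piecewise affine $\phi_0$ with $B=0$ and $N=2\nu$. This is the upper bound in (ii).

\subsubsection{The lower bound}

Fix a piece $\Gamma$, on which $\phi_0$ equals the affine function $\alpha$. Fix a vertex of $\Gamma$ and take it as the origin. Choose faces $\{0\}=F_0\subset F_1\subset\dots\subset F_d=\Gamma$ with $\dim F_i=i$. For $1\le i\le d$, choose a facet of $\Gamma$ that contains $F_{i-1}$ but not $F_i$. Let $s_i$ be a linear form that vanishes on this facet and is positive inside $\Gamma$.

The forms $s_1,\dots,s_d$ are a system of coordinates. If a nonzero form $\sum_ic_is_i$ is nonnegative on $\Gamma$, then its first nonzero coefficient $c_i$ is positive, as one sees by restricting it to $F_i$. So for small $\theta\in(0,1)$, the set
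\[
W:=\{0<s_1<\theta,\ \ 0<s_{i+1}<\theta s_i\text{ for }1\le i<d\}
\]
lies in the interior of $\Gamma$. For small $\theta$, the $\nu$ sets obtained from the different pairs of a piece and a vertex are disjoint.

Each chosen facet either lies in the boundary of $\Omega$, or separates $\Gamma$ from a piece on which $\phi_0-\alpha$ is a negative multiple of $s_i$. Thus there is $\gamma>0$ such that $\phi_0-\alpha\ge\gamma\max(0,-s_i)$ on $\Omega$ for every $i$. It follows that
\[
|s_i(y)|\le s_i(x)+t/\gamma\qt{for $x\in W$ and $y\in M(x,t)$.}
\]
Let $p_0$ be the constant density of $P$ in the coordinates $s$. For $x\in W$ with $s_d(x)\ge n^{-1/10}$, put
\[
t_0:=\sigma\Big(4^dnp_0\prod_is_i(x)\Big)^{-1/2}=O(n^{-7/20}).
\]
For large $n$ we have $t_0\le\min(\sigma,\gamma n^{-1/10})$. Then $t_0^2m(x,t_0)\le\sigma^2$, and so $\omega(x)\ge t_0$. Therefore
\[
\int_W\omega^2\,dP\ge\frac{\sigma^2}{4^dn}\int_{W\cap\{s_d\ge n^{-1/10}\}}\frac{ds}{s_1\cdots s_d}=(1+o(1))\,\frac{\sigma^2(\log n)^d}{40^d\,d!\,n}.
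\]
Adding these $\nu$ contributions completes the proof. \qed

\section{Optimality at every convex function}\label{opt}

Theorem~\ref{main} says how much the LSE adapts. We now show that no estimator adapts more. For $K\ge1$, define the neighborhood
\[
N_K(\phi_0):=\big\{\phi\in\C:\ \|\phi-\phi_0\|_P^2\le KR_n(\phi_0)\big\}.
\]

\begin{thm}\label{minimax}
For every $\phi_0\in\C$ and $K\ge1$,
\[
cR_n(\phi_0)\le\inf_{\tilde\phi}\sup_{\phi\in N_K(\phi_0)}\E_\phi\ell^2(\tilde\phi,\phi)\le\sup_{\phi\in N_K(\phi_0)}\E_\phi\ell^2(\lse,\phi)\le C\sqrt K\,R_n(\phi_0).
\]
The infimum is over all estimators, including those that depend on $\phi_0$, $P$ and $\sigma$.
\end{thm}

With $K=1$, the theorem says that the LSE is within an absolute constant of the best estimator designed for that neighborhood. For large $K$, the risk of the LSE is much smaller than the squared radius $KR_n(\phi_0)$. So $\sqrt{R_n(\phi_0)}$ is, up to constants, the largest radius at which the data cannot improve on the guess $\phi_0$ by more than a constant factor.

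\begin{proof}
The lower bound follows from Theorem~\ref{prior}. For the upper bound, let $\phi\in N_K(\phi_0)$ be the true function, and write $r:=\E_\phi\|\lse-\phi\|_n^2$, which is at most $\sigma^2$. As in~\eqref{basic}, $\|\lse-\phi\|_n^2\le\ip{\xi}{\lse-\phi}$. Also $\E\ip{\xi}{\phi-\phi_0}=0$. Theorem~\ref{upper}, applied at $\phi_0$, gives for $\lambda\le1$
\begin{align*}
r\le\E_\phi\ip{\xi}{\lse-\phi_0}&\le\E G(\lambda)+\lambda\,\E_\phi\|\lse-\phi_0\|_n^2\\
&\le CR_n(\phi_0)/\lambda+2\lambda r+2\lambda KR_n(\phi_0).
\end{align*}
Now take $\lambda=1/(4\sqrt K)$.
\end{proof}

\section{Misspecified models and heavy tails}\label{mis}

Suppose now that $Y_i=f_0(X_i)+\xi_i$, where $f_0$ is any measurable function and the errors satisfy only (E). Their distribution may depend on the covariates. For $d=1$, sharp oracle inequalities were proved by \citet{Bellec18}, and bounds under weak moment conditions by \citet{HW18}.

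\begin{thm}\label{oracle}
Under {\rm (E)},
\[
\E\,\ell^2(\lse,f_0)\le\inf_{\phi\in\C}\big\{\|\phi-f_0\|_P^2+CR_n(\phi)\big\}.
\]
If $f_0=\phi_0$ is convex, then every measurable version of the LSE also satisfies
\[
\E\int\min\big\{(\lse-\phi_0)^2,\sigma^2\big\}\,dP\le CR_n(\phi_0).
\]
\end{thm}

In particular, all the upper bounds of Section~\ref{risk} remain valid for errors with two moments. Some truncation is needed in the second inequality, because the least squares criterion does not bound $\lse$ from above outside the convex hull of the covariates.

\begin{proof}
The first part starts from the deterministic inequality used by \citet{Bellec18}. The fitted values are a projection on a convex set. So for every $\phi\in\C$,
\[
\|Y-\lse\|_n^2\le\|Y-\phi\|_n^2-\|\lse-\phi\|_n^2 .
\]
Substituting $Y=f_0+\xi$ gives
\[
\|\lse-f_0\|_n^2\le\|\phi-f_0\|_n^2+2\ip{\xi}{\lse-\phi}-\|\lse-\phi\|_n^2 .
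\]
By Theorem~\ref{upper}, applied with $\phi$ in place of $\phi_0$, the last two terms together have expectation at most $CR_n(\phi)$.

For the second part, let $\hat v=\lse-\phi_0$, and split the integral over the cells $S_j$. Recall that $P(S_j)\le Cm_j/n$. A cell with $m_j\le1$ contributes at most $\sigma^2P(S_j)\le Ce_j/n$. For a cell with $m_j>1$, we use~\eqref{supbd} on the event $\G$ of that cell and~\eqref{bad} on its complement. Its expected contribution is at most
\[
\frac Cn\big(\E\|\hat v\|_{T_j}^2+\sigma^2+\sigma^2m_j\exp(-cm_j)\big)\le\frac Cn\big(\E\|\hat v\|_{T_j}^2+e_j\big).
\]
By Lemma~\ref{cells}, the total is at most $C(\E\|\hat v\|_n^2+R_n(\phi_0))$. The first part bounds this by $CR_n(\phi_0)$.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{lemma}\label{few}
If each of the $2^d$ closed orthants based at $x\in\R^d$ contains a point of a finite set $A$, then $x$ lies in the convex hull of $A$.

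Further, let $\beta:=1/(2\sqrt d)$, and consider the following subcubes of the open unit ball:
\[
Q_0:=(-\beta/3,\beta/3)^d,\qquad Q_\varepsilon:=\{y:\beta<\varepsilon_iy_i<2\beta\text{ for all }i\},\quad\varepsilon\in\{\pm1\}^d .
\]
Let $f$ be convex on the open unit ball, and suppose that each of these cubes contains a point at which $|f|\le D$. Then $|f|\le3D$ on $Q_0$, and $f$ is $CD$-Lipschitz on $Q_0/2$.
\end{lemma}

\begin{proof}
If $x$ were outside the convex hull, some $\theta$ would satisfy $\theta\cdot(z-x)>0$ for all $z\in A$. This fails for a point $z$ in the orthant whose signs are opposite to those of $\theta$.

By this fact, the convex hull of the given points of the cubes $Q_\varepsilon$ contains $[-\beta,\beta]^d$. So $f\le D$ on that cube. Let $z\in Q_0$ satisfy $f(z)\ge-D$. For $y\in Q_0$, the point $2z-y$ lies in $[-\beta,\beta]^d$, and hence $f(y)\ge2f(z)-f(2z-y)\ge-3D$. The Lipschitz bound follows because the difference quotients of $f$ are monotone along lines.
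\end{proof}

\begin{lemma}\label{box}
Let $P$ be uniform on $\Omega$, and let $Q$ be a parallelepiped whose concentric dilate $3Q$ lies in $\Omega$. If $\phi_0$ is uniformly within $B$ of an affine function on $3Q$, then
\[
\int_Q\omega^2\,dP\le CP(Q)^{d/(d+4)}\Big(\frac{B^{d/2}\sigma^2}{n}\Big)^{4/(d+4)}+C\sigma^2\min\Big\{P(Q),\frac1n\Big\}.
\]
\end{lemma}

\begin{proof}
We may assume that $Q=[0,1]^d$ and $|\phi_0|\le B$ on $3Q$. Then $\phi_0$ is $4B$-Lipschitz on $2Q$. Let $z_1,\dots,z_d$ be the coordinate vectors, and let $0<r\le1/2$. The integral of the second difference telescopes along each line parallel to $z_i$, which gives
\[
\int_Q\Delta(x,rz_i)\,dx\le8Br^2 .
\]
So outside a subset of $Q$ of volume at most $CBr^2/t$, we have $\Delta(x,rz_i)\le t$ for all $i$. For such $x$, the set $M(x,t)$ contains the convex hull of the points $\pm rz_i$. Hence $m(x,t)\ge n_Q(2r)^d$, where $n_Q:=nP(Q)/d!$.

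Put $t_1:=\sigma/\sqrt{n_Q}$ and $t_2:=(B^{d/2}\sigma^2/n_Q)^{2/(d+4)}$. For $t\ge t_1$, choose $r\le1/2$ so that $t^2n_Q(2r)^d=\sigma^2$. This gives
\[
\big|\{x\in Q:\omega(x)>t\}\big|\le CBr^2/t\le C(t_2/t)^{(d+4)/d}.
\]
The exponent exceeds $2$ because $d\le3$. So the mean of $\omega^2$ over $Q$ is at most $C(t_1^2+t_2^2)$. It is also at most $\sigma^2$. Multiplying by $P(Q)$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Bal\'azs et~al., 2015]{BGS15}
Bal\'azs, G., Gy\"orgy, A., and Szepesv\'ari, C. (2015).
\newblock Near-optimal max-affine estimators for convex regression.
\newblock {\em Proceedings of AISTATS}, 38:56--64.

\bibitem[B\'ar\'any and Larman, 1988]{BL88}
B\'ar\'any, I. and Larman, D.~G. (1988).
\newblock Convex bodies, economic cap coverings, random polytopes.
\newblock {\em Mathematika}, 35:274--291.

\bibitem[Bellec, 2018]{Bellec18}
Bellec, P.~C. (2018).
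\newblock Sharp oracle inequalities for least squares estimators in shape restricted regression.
\newblock {\em Ann. Statist.}, 46:745--780.

\bibitem[Bronshtein, 1976]{Bronshtein76}
Bronshtein, E.~M. (1976).
\newblock $\epsilon$-entropy of convex sets and functions.
\newblock {\em Siberian Math. J.}, 17:393--398.

\bibitem[Cai et~al., 2013]{CLX13}
Cai, T.~T., Low, M.~G., and Xia, Y. (2013).
\newblock Adaptive confidence intervals for regression functions under shape constraints.
\newblock {\em Ann. Statist.}, 41:722--750.

\bibitem[Chatterjee, 2014]{Chat14}
Chatterjee, Sourav (2014).
\newblock A new perspective on least squares under convex constraint.
\newblock {\em Ann. Statist.}, 42:2340--2381.

\bibitem[Chatterjee, 2016]{Chat16}
Chatterjee, Sabyasachi (2016).
\newblock An improved global risk bound in concave regression.
\newblock {\em Electron. J. Stat.}, 10:1608--1629.

\bibitem[Ewald et~al., 1970]{ELR70}
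Ewald, G., Larman, D.~G., and Rogers, C.~A. (1970).
\newblock The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space.
\newblock {\em Mathematika}, 17:1--20.

\bibitem[Feng et~al., 2021]{FGKS21}
Feng, O.~Y., Guntuboyina, A., Kim, A.~K.~H., and Samworth, R.~J. (2021).
\newblock Adaptation in multivariate log-concave density estimation.
\newblock {\em Ann. Statist.}, 49:129--153.

\bibitem[Gao and Wellner, 2017]{GW17}
Gao, F. and Wellner, J.~A. (2017).
\newblock Entropy of convex functions on $\R^d$.
\newblock {\em Constr. Approx.}, 46:565--592.

\bibitem[Guntuboyina and Sen, 2015]{GS15}
Guntuboyina, A. and Sen, B. (2015).
\newblock Global risk bounds and adaptation in univariate convex regression.
\newblock {\em Probab. Theory Related Fields}, 163:379--411.

\bibitem[Han and Wellner, 2016]{HW16}
Han, Q. and Wellner, J.~A. (2016).
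\newblock Multivariate convex regression: global risk bounds and adaptation.
\newblock arXiv:1601.06844.

\bibitem[Han and Wellner, 2018]{HW18}
Han, Q. and Wellner, J.~A. (2018).
\newblock Robustness of shape-restricted regression estimators: an envelope perspective.
\newblock arXiv:1805.02542.

\bibitem[Hildreth, 1954]{Hildreth54}
Hildreth, C. (1954).
\newblock Point estimates of ordinates of concave functions.
\newblock {\em J. Amer. Statist. Assoc.}, 49:598--619.

\bibitem[H\"ormander, 1983]{Hormander}
H\"ormander, L. (1983).
\newblock {\em The Analysis of Linear Partial Differential Operators I}.
\newblock Springer, Berlin.

\bibitem[Kur et~al., 2019]{KDR19}
Kur, G., Dagan, Y., and Rakhlin, A. (2019).
\newblock Optimality of maximum likelihood for log-concave density estimation and bounded convex regression.
\newblock arXiv:1903.05315.

\bibitem[Kur et~al., 2024]{KGGS24}
Kur, G., Gao, F., Guntuboyina, A., and Sen, B. (2024).
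\newblock Convex regression in multidimensions: suboptimality of least squares estimators.
\newblock {\em Ann. Statist.}, 52:2791--2815.

\bibitem[Lim and Glynn, 2012]{LG12}
Lim, E. and Glynn, P.~W. (2012).
\newblock Consistency of multidimensional convex regression.
\newblock {\em Oper. Res.}, 60:196--208.

\bibitem[Lov\'asz and Vempala, 2007]{LV07}
Lov\'asz, L. and Vempala, S. (2007).
\newblock The geometry of logconcave functions and sampling algorithms.
\newblock {\em Random Structures Algorithms}, 30:307--358.

\bibitem[Macbeath, 1952]{Macbeath52}
Macbeath, A.~M. (1952).
\newblock A theorem on non-homogeneous lattices.
\newblock {\em Ann. of Math.}, 56:269--293.

\bibitem[Seijo and Sen, 2011]{SS11}
Seijo, E. and Sen, B. (2011).
\newblock Nonparametric least squares estimation of a multivariate convex regression function.
\newblock {\em Ann. Statist.}, 39:1633--1657.

\bibitem[Shang, 2026]{Shang26}
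Shang, Z. (2026).
\newblock On the instance-specific sharp rates for constrained least squares estimators in the sequence model.
\newblock arXiv:2611.11959.

\bibitem[Tsybakov, 2009]{Tsybakov}
Tsybakov, A.~B. (2009).
\newblock {\em Introduction to Nonparametric Estimation}.
\newblock Springer, New York.

\bibitem[van~der Vaart and Wellner, 1996]{VW96}
van~der Vaart, A.~W. and Wellner, J.~A. (1996).
\newblock {\em Weak Convergence and Empirical Processes}.
\newblock Springer, New York.

\end{thebibliography}

\end{document}
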